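# Infinitely many extremal domains in every closed Riemannian manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each $n\ge2$ there is $\theta_n>0$ such that every closed Riemannian $n$-manifold $M$ contains infinitely many smooth extremal domains for the first Dirichlet eigenvalue of each volume in $[(1-\theta_n)|M|,|M|)$. Every sufficiently large number of boundary components occurs, and for volumes close to $|M|$ every positive number occurs. The eigenvalue can be prescribed arbitrarily in place of the volume. No symmetry, genericity or nondegeneracy is assumed. As a consequence, in every dimension at least three, the one-phase Bernoulli problem has homogeneous solutions with an isolated singularity of infinitely many topological types.

## 1. Introduction

Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $n\ge2$. A smooth connected domain $\Omega\subsetneq M$ is *extremal* if it is a critical point of the first Dirichlet eigenvalue $\lambda_1$ under volume-preserving deformations. Equivalently [EI, PS], there is a solution of
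$$
\Delta u+\lambda u=0,\quad u>0\ \text{ in }\Omega,\qquad u=0,\quad |\nabla u|=\text{const}\ \text{ on }\partial\Omega .
$$
The constant must be the same on all components of $\partial\Omega$. Extremal domains are the spectral counterparts of constant mean curvature hypersurfaces. In analogy with Yau's problem for minimal hypersurfaces, one may ask whether every closed manifold contains infinitely many of them with a given volume, or with a given eigenvalue.

### Previous results

* Pacard and Sicbaldi [PS] constructed small extremal perturbations of geodesic balls near nondegenerate critical points of the scalar curvature. Delay and Sicbaldi [DS] removed the nondegeneracy assumption.
* Sicbaldi [S] constructed extremal complements of one small perturbed ball. For closed $M$ this requires $n\ge4$ and a nondegenerate critical point of the scalar curvature. Delay and Sicbaldi [DS, §1] asked for such domains in every closed manifold, and in particular in flat $2$-tori.
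* Lamboley and Sicbaldi [LS] proved that a minimizer of $\lambda_1$ exists for each volume. It is smooth below the critical dimension of the one-phase problem, which is seven by the recent preprint [O]. This gives one domain for each volume, with no control of its topology.
* Hines, Kolesar and McGrath [HKM] used symmetry to construct extremal domains with $\lambda_1=2$ in the round $S^2$, with any large number of holes. They also constructed domains with $\lambda_1=3$ and $m^2$ holes in $S^3$, for large $m$.
* Firester, Tsiamis and Zhao [FTZ] constructed extremal domains in round spheres from isoparametric foliations. These have at most two boundary components. As noted there, they include all previously known homogeneous one-phase solutions other than those of [HKM].

### New results

We say that $\Omega$ *has $N$ holes* if $M\setminus\Omega$ is a disjoint union of exactly $N$ smoothly embedded closed balls.

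**Theorem A.** *For each $n\ge2$ there is $\theta_n>0$ with the following property. For every closed connected Riemannian $n$-manifold $M$ there are $N_0(M)$ and $\theta_0(M)>0$ such that $M$ contains an extremal domain of volume $(1-\theta)|M|$ with $N$ holes whenever*

*(a) $0<\theta\le\theta_n$ and $N\ge N_0(M)$, or*

*(b) $0<\theta\le\theta_0(M)$ and $N\ge1$.*

**Theorem B.** *There is $c(M)>0$ such that, for every $N\ge1$ and every $\lambda\in(0,c(M)N^{2/n}]$, the manifold $M$ contains an extremal domain with $N$ holes and $\lambda_1=\lambda$. In particular, every positive number is the first eigenvalue of infinitely many pairwise non-homeomorphic extremal domains in $M$.*

The case $N=1$ of Theorem A(b) solves the existence problem of [DS]. Lifting from flat tori gives periodic solutions in $\mathbb R^n$ for every lattice. Taking $M=S^n$ and $\lambda=n$ in Theorem B, and setting $U(x)=|x|\,u(x/|x|)$, gives the following.

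**Corollary C.** *For every $n\ge2$ and all sufficiently large $N$ there is a one-homogeneous function $U\ge0$ on $\mathbb R^{n+1}$ with*
$$\Delta U=0\ \text{ in }\{U>0\},\qquad |\nabla U|=1\ \text{ on }\partial\{U>0\}\setminus\{0\},$$
*whose free boundary is the cone over $N$ disjoint smooth $(n-1)$-spheres.*

To my knowledge, infinitely many topological types were previously known only in $\mathbb R^3$ and $\mathbb R^4$. The method does not reach volumes below $(1-\theta_n)|M|$.

### Method

We prescribe the centres and volumes of the holes, solve for their shapes, and then *maximize* $\lambda_1$ over centres and volumes. This type of variational reduction comes from [PX, DS], and the linearized shape operator is the one in [S].

The difficulty is to show, uniformly in $N$, that at the maximum the holes stay apart and have nearly equal sizes. We do this by moving one hole to a place where the eigenfunction is larger. The idea is modelled on Lieb's separation argument for Coulomb systems (see [RS]). A Coulomb-type energy is also used by Chu and Stern [CS] to double minimal surfaces in generic metrics. Here the effect of the move is controlled by a Picone identity, so we need neither a spectral gap nor nondegeneracy of the maximum.

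## 2. Setting

Let $\omega$ be the volume of the Euclidean unit ball, and put
$$\Gamma(t)=\frac{t^{2-n}}{n(n-2)\omega}\quad(n\ge3),\qquad \Gamma(t)=\frac1{2\pi}\log\frac1t\quad(n=2).$$
Let $\mathcal R(M,g)$ be the best constant in
$$(\psi_{B(x,1)}-\psi_{B(y,1)})^2\le\mathcal R\int_M|\nabla\psi|^2\qquad(x,y\in M),$$
where the subscripts denote averages.

In §§2–6 we consider a sequence $(M_k,g_k,N_k,r_k)$ with $r_k\to0$, and we drop the index $k$. Put $\varepsilon=1/\Gamma(r)$, so that $\varepsilon\to0$. We assume:

* **(H1)** $|M|\ge N$.
* **(H2)** The metric $\varepsilon^2g$ has injectivity radius at least $1$ and satisfies $|\nabla^m\mathrm{Rm}|\le1$ for $0\le m\le10$.
* **(H3)** Either (I) $\varepsilon\mathcal R\to0$, or (II) $n=2$ and $|M|=N$.

In §7 we arrange these hypotheses by rescaling. By (H2), $g_{ij}=\delta_{ij}+O(\varepsilon^2|x|^2)$ in normal coordinates $x$.

We use small dimensional constants $\sigma<\sigma_1<\frac12$, fixed in Lemma 3, and $d$, fixed in §6. Put $\rho=d/10$ and $\alpha=\frac12$.

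**Convention.** The constants in $c$, $C$, $O(\cdot)$ depend only on $n$, and **not on $d$**. Further dependence is shown by subscripts. The symbol $o(1)$ refers to $k\to\infty$ with $d$ fixed, and is uniform over all configurations of holes. All statements are for large $k$.

A *hole with centre $p$ and size $s$* is a set given in normal coordinates at $p$ by
$$K=\{|x|\le r\,w(x/|x|)\},\qquad \|w-1\|_{C^{2,\alpha}(S^{n-1})}\le\sigma_1,$$
such that
$$|K|=\omega(rs)^n,\qquad \int_Kx\,dV=0 .$$
A configuration $(p_j,s_j)_{j=1}^N$ is *admissible* if
$$\operatorname{dist}(p_i,p_j)\ge d\ \ (i\ne j),\qquad |s_j-1|\le\sigma,\qquad \sum_j s_j^n=N .$$
By (H1), admissible configurations exist if $d$ is small.

Let $K_j$ be holes with an admissible configuration. We call $\Omega=M\setminus\bigcup K_j$ *reduced* if its positive first eigenfunction $u$ satisfies
$$|\nabla u|^2=a_j\,(1+b_j\cdot x/r)\quad\text{on }\partial K_j\tag{2.1}$$
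for some $a_j>0$ and $b_j\in\mathbb R^n$, where $x$ denotes normal coordinates at $p_j$. Every reduced domain is connected and has volume $|M|-N\omega r^n$.

**Proposition 1.** *For a suitable dimensional constant $d$ and all large $k$:*

1. *Every admissible configuration carries a reduced domain. Its first eigenvalue is determined by the configuration.*
2. *The eigenvalue $\lambda_1$ attains a maximum among reduced domains. Every maximizer is extremal, has centres more than $3d$ apart, and satisfies $\|w_j-1\|_{C^{2,\alpha}}=o(1)$ and $\lambda_1\ge c\varepsilon N/|M|$.*

We begin with an upper bound. Let $\varphi_j$ vanish on $B(p_j,2r)$, equal $1$ outside $B(p_j,c)$, and be affine in $\Gamma(|x|)$ in between. Its Dirichlet energy is $O(\varepsilon)$. For small $c$, the function $\min_j\varphi_j$ equals $1$ on at least half of $M$. Hence, whenever $K_j\subset B(p_j,2r)$ for all $j$,
$$\lambda_1\le C\varepsilon N/|M|\le C\varepsilon.\tag{2.2}$$
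From now on $0\le\lambda\le C\varepsilon$. In particular, $\Delta+\lambda$ satisfies the maximum principle on unit balls.

## 3. Construction of reduced domains

Fix $p$. We call $B=B(p,\rho)$ its *cell* and write $S=\partial B$. On spheres centred at $p$, $\partial_\nu$ denotes the radial derivative. Functions on such spheres are identified with functions on $S^{n-1}$.

For $r/2\le t\le2r$, let $E_{\lambda,t}f$ solve $(\Delta+\lambda)E=0$ in $\{t<|x|<\rho\}$, with value $0$ on the inner sphere and $f$ on $S$. Put
$$Z_t=E_{\lambda,t}1,\qquad \phi_t=\frac{\Gamma(t)-\Gamma(|x|)}{\Gamma(t)-\Gamma(\rho)} .$$

**Lemma 2.**

1. *If $(\Delta+\lambda)Y=F$ in this annulus and $Y$ vanishes on its boundary, then $|Y|\le\|F\|_\infty Z_t$. In particular, $Z_t=(1+O(\varepsilon))\phi_t$.*
2. *For continuous $f>0$, the function $\partial_\nu E_{\lambda,t}f$ on the inner sphere, divided by its mean, is $1+o(1)$ in $C^{1,\alpha}$, uniformly in $f$.*

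*Proof.* The function $W=Z_t-(|x|^2-t^2)$ is nonnegative on the boundary and satisfies $(\Delta+\lambda)W\le-1$. So $|Y|\le\|F\|_\infty W\le\|F\|_\infty Z_t$. Since $(\Delta+\lambda)\phi_t=O(\varepsilon)$, part 1 follows.

For part 2, take any sequence of data, dilate by $1/t$, and normalize the solution to equal $1$ at a point of $\{|y|=2\}$. By Harnack's inequality, the maximum principle and Schauder estimates, a subsequence converges in $C^{2,\alpha}_{\rm loc}(\{|y|\ge1\})$. The limit is a positive harmonic function vanishing on the unit sphere. Such a function is radial, by the Kelvin transform and Bôcher's theorem. ∎

**Lemma 3.** *Let $f>0$ be continuous on $S$ and let $|s-1|\le\sigma$. There is a unique hole $K$ with centre $p$ and size $s$ such that the solution of*
$$(\Delta+\lambda)u=0\ \text{ in }B\setminus K,\qquad u=0\ \text{ on }\partial K,\qquad u=f\ \text{ on }S$$
*satisfies (2.1). It depends continuously on $(\lambda,f)$, and $\|w-s\|_{C^{2,\alpha}}+|b|=o(1)$. If $\frac12\le f\le2$, then*
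$$\|w-s\|_{C^{2,\alpha}}+|b|\le C\varepsilon+o(1)\|f-1\|_\infty.\tag{3.1}$$
*Consider a second such solution in the same cell, with data $(\lambda',f',s')$ and $\frac12\le f'\le2$. Its hole may be centred at $p'=\exp_p(rz)$ with $z$ small; then (2.1) is understood at $p'$, and $w'$ denotes the radial graph function seen from $p$. We have*
$$\|w'-w\|_{C^{2,\alpha}}+\Big|\frac{a'}a-1\Big|+|b'-b|\le C_d\big(\|f'-f\|_{L^2(S)}+|\lambda'-\lambda|+|s'-s|+|z|\big).\tag{3.2}$$

*Proof.* **Reduction to a fixed scale.** Put $y=x/r$, $D=\{|y|<2\}$ and $\hat g=r^{-2}g$. Then $\hat g$ tends to the Euclidean metric in $C^4(\bar D)$.

Let $\gamma>0$ be the mean of $r\partial_\nu E_{\lambda,2r}f$ on $\{|x|=2r\}$, and put $e=\gamma^{-1}r\partial_\nu E_{\lambda,2r}f$. Define $\mathcal D\varphi=-r\partial_\nu Y$ on the same sphere, where $(\Delta+\lambda)Y=0$ in $\{2r<|x|<\rho\}$, $Y=\varphi$ on the inner sphere, and $Y=0$ on $S$. For $U(y)=u(ry)/\gamma$ and $\hat K=K/r$, the Dirichlet problem is equivalent to
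$$(\Delta_{\hat g}+r^2\lambda)U=0\ \text{ in }D\setminus\hat K,\qquad U=0\ \text{ on }\partial\hat K,\qquad \partial_\nu U+\mathcal DU=e\ \text{ on }\partial D.\tag{3.3}$$

By Lemma 2, $e\to1$ in $C^{1,\alpha}$, and $|Y|\le\|\varphi\|_\infty(1-\phi_{2r}+C\varepsilon)$. So limits of the rescaled functions $Y$ are bounded exterior harmonic functions, and they decay if $n\ge3$. Apply Schauder estimates to the difference between $Y$ and the corresponding Euclidean extension of $\varphi$. This gives $\mathcal D\to\mathcal D_\infty$ in the operator norm $C^{2,\alpha}\to C^{1,\alpha}$, where $\mathcal D_\infty$ multiplies spherical harmonics of degree $m$ by $(m+n-2)/2$.

**Implicit function theorem.** Put $X(y)=r^{-1}\exp_{p'}^{-1}(\exp_p(ry))$, identifying tangent spaces by parallel transport. Then
$$\|X-(y-z)\|_{C^4(\bar D)}=o(1)|z|.\tag{3.4}$$
We must find a zero of
$$\mathcal F(w,\hat a,b)=\Big(\big[|\nabla U|^2_{\hat g}-\hat a(1+b\cdot X)\big]_{\partial\hat K},\ \ |\hat K|_{\hat g}-\omega s^n,\ \ \int_{\hat K}X\,dV_{\hat g}\Big),$$
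and then $a=\hat a\gamma^2/r^2$. We regard $(\hat g,r^2\lambda,\mathcal D,e,X,s)$ as independent parameters near the model value $(\delta_{ij},0,\mathcal D_\infty,1,y,1)$.

Pull (3.3) back to $\{1<|y|<2\}$ by a radial diffeomorphism that is affine in $w$ and is the identity near $\partial D$. At the model, with $w=1$, this linear problem is an isomorphism in Hölder spaces. Indeed, it reduces to inverting the sum of $\mathcal D_\infty$ and the Dirichlet-to-Neumann map of the annulus, which is a first-order elliptic operator with positive eigenvalues. Thus $\mathcal F$ is a $C^1$ map into $C^{1,\alpha}\times\mathbb R\times\mathbb R^n$, jointly with the parameters.

At the model, $U$ is radial with $U'(1)=\kappa_0>0$. Vary $w$ by a spherical harmonic $Y_m$ of degree $m$. Then $U$ varies by $-\kappa_0|y|^{2-n-m}Y_m$. Since $U''(1)=-(n-1)\kappa_0$, the boundary value of $|\nabla U|^2$ varies by
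$$2\kappa_0^2(m-1)Y_m .$$
This first-order elliptic operator is invertible on degrees $m\ge2$. The last two components of $\mathcal F$ determine the parts of $w$ of degree $0$ and $1$. The variables $(\hat a,b)$ supply those degrees in the first component. So $D\mathcal F$ is invertible.

The implicit function theorem gives, for small $\sigma_1$ and then smaller $\sigma$, a unique zero with $\|w-1\|_{C^{2,\alpha}}\le\sigma_1$, which is Lipschitz in the parameters. Here $(\hat a,b)$ is automatically near its model value when $w$ is. If $s$ is the only parameter changed, the zero has $w\equiv s$ and $b=0$. This proves the first assertions.

**Proof of (3.1).** Evaluate $\mathcal F$ at $w\equiv s$ and $b=0$, with $\hat a$ the mean of $|\nabla U|^2$. The corresponding solution is $Z_{rs}+E_{\lambda,rs}(f-1)$. By Lemma 2(1) and Schauder estimates, the normal derivative of the first term is constant up to a relative error $O(\varepsilon)$. Apply Lemma 2(2) to the data $2+(f-1)/\|f-1\|_\infty$ and $2$, and subtract. This shows that the nonconstant part of the normal derivative of the second term gives a relative error $o(1)\|f-1\|_\infty$. The other two components of $\mathcal F$ are $O(\varepsilon^2)$. The uniform local invertibility of $\mathcal F$ gives (3.1).

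**Proof of (3.2).** The Poisson formula in $B$ bounds $|E_{\lambda,2r}(f'-f)|$ by $C_d\|f'-f\|_{L^2(S)}$ on $\{|x|=\rho/2\}$. The maximum principle and Lemma 2(1) then give
$$|E_{\lambda',2r}f'-E_{\lambda,2r}f|\le C_d\big(\|f'-f\|_{L^2(S)}+|\lambda'-\lambda|\big)Z_{2r}\qquad(|x|\le\rho/2).$$
By Schauder estimates at scale $r$,
$$|\gamma'/\gamma-1|+\|e'-e\|_{C^{1,\alpha}}\le C_d\big(\|f'-f\|_{L^2(S)}+|\lambda'-\lambda|\big).$$
Likewise $\|\mathcal D'-\mathcal D\|\le C|\lambda'-\lambda|$. Now use (3.4) and the Lipschitz dependence on the parameters. ∎

**Existence of reduced domains.** Fix an admissible configuration, with cells $B_j$ and $S_j=\partial B_j$. Given functions $w_j$ with $\|w_j-1\|_{C^{2,\alpha}}\le\sigma_1$, take the first eigenpair $(\lambda,u)$ of the complement of the corresponding sets. Apply Lemma 3 in each cell with $f_j=u|_{S_j}$ to obtain new functions $w_j$.

This defines a continuous self-map of a closed convex subset of $(C^{2,\alpha})^N$. It is compact: after normalizing their means to be $1$, the $f_j$ lie in a compact set of positive continuous functions, by Harnack's inequality and interior estimates. Schauder's fixed point theorem gives a reduced domain.

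Any sequence of reduced domains in the fixed manifold $M$ has a subsequence converging in $C^{2,\alpha'}$ for $\alpha'<\alpha$. The eigenpairs converge, and the limit is reduced. Hence $\lambda_1$ attains its maximum.

## 4. Filling in the holes

Let $\Omega$ be reduced and extend $u$ by zero. Then
$$(\Delta+\lambda)u=\sum_j\mu_j,\qquad \mu_j=|\nabla u|\,\mathcal H^{n-1}|_{\partial K_j}.$$
Write $|\mu_j|$ for the total mass.

Define $v=u$ outside the cells. In $B_j$, let $v$ solve $(\Delta+\lambda)v=0$ with boundary value $f_j=u|_{S_j}$. Then $v$ is positive and Lipschitz on $M$. Let $G$ and $P$ be the Green function and the Poisson kernel of $-\Delta-\lambda$ in $B_j$. We have $v-u=\int G(\cdot,x)\,d\mu_j(x)\ge0$ in $B_j$, and
$$(\Delta+\lambda)v=\sum_jh_j\,\mathcal H^{n-1}|_{S_j},\qquad h_j=\int P(x,\cdot)\,d\mu_j(x)=(1+o(1))\frac{|\mu_j|}{|S_j|}.\tag{4.1}$$

Spherical means are always taken with respect to the standard angular measure. We write $\bar F(t)$ for the mean on $\{|x|=t\}$ and $\bar f_j$ for the mean of $f_j$.

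Suppose $F$ is continuous and $\Delta F$ is a measure. Away from the origin, $\Delta\Gamma(|x|)=O(\varepsilon^2|x|^{2-n})$. So Green's formula gives, for $0\le t_1<t_2\le1$,
$$\bar F(t_2)-\bar F(t_1)=\int_{|x|<t_2}\big[\Gamma(\max(|x|,t_1))-\Gamma(t_2)\big]\,d(\Delta F)+O\Big(\varepsilon^2\sup_{|x|\le t_2}|F|\Big).\tag{4.2}$$
By Harnack's inequality, $f_j\asymp\bar f_j$. Taking $F=u$, $t_1=0$ and $t_2=\rho$, we obtain
$$\int\big(\Gamma(|x|)-\Gamma(\rho)\big)\,d\mu_j=(1+O(\varepsilon))\bar f_j,\qquad\text{so}\qquad|\mu_j|\asymp\varepsilon\bar f_j.\tag{4.3}$$

**Lemma 4.** *If $\operatorname{dist}(x,y)\le3$, then $v(y)/v(x)=1+O_d(\sqrt\varepsilon)$. For each fixed $L$, if $\operatorname{dist}(x,y)\le L\varepsilon^{-1/2}$, then $v(y)/v(x)\le C_{d,L}$.*

*Proof.* By (4.1) and (4.3), $|\Delta v|\le v\,\mathfrak m$ for a measure $\mathfrak m$ satisfying
$$\mathfrak m(B(x,t))\le C_d\,\varepsilon\,(t^{n-1}+t^n)\qquad(t\le c/\varepsilon).$$
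Let $Q(t)=\max\{v(y)/v(x):\operatorname{dist}(x,y)\le t\}$. This function is continuous, $Q(0)=1$, and $Q(mt)\le Q(t)^m$ for integers $m\ge1$.

Suppose $Q(t)\le2$ and $t\le\varepsilon^{-1/2}$. On $B(x,mt)$ write $v=H+W$, where $H>0$ is the harmonic function with the boundary values of $v$. The standard Green function bounds give
$$|W|\le C_{d,m}\,\varepsilon(t+t^2)\,v(x).$$
For $m\ge2$ we also have $|\nabla\log H|\le C/(mt)$ on $B(x,t)$. Therefore
$$Q(t)\le e^{C/m}+C_{d,m}\,\varepsilon(t+t^2).$$
Fix $m$ large. By continuity, $Q(t)<2$ up to $t=c_d\varepsilon^{-1/2}$. This proves the second claim.

Use the same decomposition at $t=c_d\varepsilon^{-1/2}$. On $B(x,3)$, the oscillation of $H$ is $O_d(\sqrt\varepsilon)v(x)$. The sources in $B(x,6)$ contribute $O_d(\varepsilon\log\frac1\varepsilon)v(x)$ to $W$. The other sources contribute $O_d(\varepsilon t)v(x)$ to $\nabla W$ on $B(x,3)$. This proves the first claim. ∎

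Put $\Gamma_j=\Gamma(rs_j)$, so that $\Gamma_j\asymp1/\varepsilon$.

**Lemma 5.** *We have*
$$|\mu_j|=\frac{\bar f_j}{\Gamma_j-\Gamma(\rho)+O(1)},\qquad \int_{S_j}h_jf_j=\frac{\bar f_j^{\,2}}{\Gamma_j-\Gamma(\rho)+O(1)},\tag{4.4}$$
$$\bar f_j=(1+o(1))\,n\omega r^{n-1}\Gamma(r)\,s_j\sqrt{a_j}.\tag{4.5}$$

*Proof.* Drop the index $j$ and normalize $\bar f=1$. By Lemma 4 and (3.1), $\|w-s\|_{C^{2,\alpha}}+|b|=o(\sqrt\varepsilon)$. So the angular density of $\mu$ is constant up to a relative error $o(\sqrt\varepsilon)$. By the volume constraint, $w-s$ has mean $o(\varepsilon)$. Taylor expansion of $\Gamma(rw)$ about $w=s$ now gives
$$\int\Gamma(|x|)\,d\mu=(1+o(\varepsilon))\,\Gamma(rs)\,|\mu| .$$
Together with (4.3), this proves the first formula.

Next, $\int_Shf=\int v\,d\mu$ by (4.1). By (4.2), $\bar v(rs)=1+O(\varepsilon)$. By Lemma 4 and interior estimates, $|\nabla v|\le C_d\sqrt\varepsilon$ near $K$. Hence $\int v\,d\mu=(1+O(\varepsilon))|\mu|$, which proves the second formula.

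Finally, $|\mu|=(1+o(1))\,n\omega(rs)^{n-1}\sqrt a$ and $\Gamma(rs)=(1+o(1))s^{2-n}\Gamma(r)$. This gives (4.5). ∎

## 5. Comparing two reduced domains

Let $\Omega$ and $\Omega'$ be reduced. We allow their configurations to differ in the following ways.

* Sizes may change, and a centre $p_j$ may move to $\exp_{p_j}(rz_j)$ with $z_j$ small. In this case we fill in $u'$ using the old cell $B_j$, and we put $\tau_j=|s_j'-s_j|+|z_j|$.
* At most one hole, with index $i$, may instead be *relocated*. It keeps its size and moves to a point $q$ at distance at least $d$ from all of $p_1,\dots,p_N$. Its new cell is $B_q=B(q,\rho)$, with boundary $S_q$.

Put
$$\psi=\frac{v'}{v},\qquad \mathcal E=\int_Mv^2|\nabla\psi|^2,\qquad \beta=\frac1{\Gamma(\rho)+2}.$$
Let $\psi_j$ and $\psi_q$ be the means of $\psi$ on $S_j$ and $S_q$. They are positive.

Test the equation for $v'$ with $v'$, test the equation for $v$ with $v\psi^2$, and subtract. This gives the Picone identity
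$$(\lambda'-\lambda)\int_Mv'^2=\mathcal E+\sum_{j\ne i}I_j+\int_{S_q}h_i'v'-\int_{S_i}h_iv\psi^2,\qquad I_j=\int_{S_j}\psi\,(h_j'f_j-h_jf_j').\tag{5.1}$$
If no hole is relocated, the last two terms are absent and the sum runs over all $j$.

**Lemma 6.** *For a suitable $C_d$, put*
$$T_j=a_j\Big(|K_j'|-|K_j|+\frac{b_j}r\cdot\int_{K_j'}x\,dV-C_d\,r^n\tau_j^2\Big).$$
*Then, for every hole that is not relocated,*
$$I_j\ge T_j\psi_j^2-\beta\int_{B_j}v^2|\nabla\psi|^2-\tfrac12|\lambda'-\lambda|\int_{B_j}v'^2 .$$

*Proof.* Drop the index $j$. Scaling $u$ and $u'$ separately, we may assume that $f$ and $\psi$ have mean $1$ on $S$. By Lemma 4, $f,f'=1+o(1)$. This remains true when the centre has moved, because filling in changes $u'$ only by a factor $1+o(1)$ at distance at least $\rho/2$ from its centres. Hence $v,v'=1+o(1)$ in $B$.

Put
$$\kappa=\|\psi-1\|_{L^2(S)},\qquad \Xi=\kappa+|\lambda'-\lambda|+\tau .$$
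The trace and Poincaré inequalities give $\kappa^2\le C_d\int_Bv^2|\nabla\psi|^2$. By (4.5),
$$c\varepsilon^2\le ar^n\le C\varepsilon.\tag{5.2}$$

By (3.2), $w'-w=O_d(\Xi)$ in $C^{2,\alpha}$, and the angular densities of $\mu'$ and $\mu$ have ratio $1+O_d(\Xi)$. The Poisson kernel is Lipschitz in $(x,\lambda)$ for $|x|\le\rho/2$. Hence $\|h'-h\|_\infty\le C_d\varepsilon\Xi$, and
$$I=\int_S(h'f-hf')+O_d(\varepsilon\kappa\Xi).$$
We have $h=\partial_\nu(u-v)$ from inside $B$. Green's identity therefore gives
$$\int_S(h'f-hf')=\int u\,d\mu'-\int u'\,d\mu+(\lambda'-\lambda)\int_B(vv'-uu').$$
The last integral is $o(1)$, since $\int_B(v-u)$ and $\int_B(v'-u')$ are $O(\varepsilon)$.

We evaluate the first two terms along each ray $\xi\in S^{n-1}$. If $w'(\xi)>w(\xi)$, then only $u\,d\mu'$ contributes. Let $\chi(\xi)$ be the cosine of the angle between the ray and the normal to $\partial K$, and let $J$ be the volume density in normal coordinates. Evaluate $J$ and $|\nabla u|$ at $rw(\xi)\xi$. The $C^2$ bound for the solution of (3.3), together with (3.2), gives
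$$u(rw'\xi)=|\nabla u|\,\chi\,r(w'-w)(1+O_d(\Xi)),\qquad d\mu'=|\nabla u|\,\chi^{-1}J\,(rw)^{n-1}(1+O_d(\Xi))\,d\xi .$$
If $w'(\xi)<w(\xi)$, the symmetric computation gives the same signed product for $-u'\,d\mu$. Using (2.1), we obtain
$$\int u\,d\mu'-\int u'\,d\mu=\Big(\int_{K'}-\int_K\Big)a\,(1+b\cdot x/r)\,dV+O_d(ar^n\Xi^2).$$

Recall that $\int_Kx\,dV=0$. By (5.2) and Young's inequality, for each fixed $\delta>0$ the sum of all error terms is at most
$$(\delta+o(1))\kappa^2+o(1)|\lambda'-\lambda|+C_{d,\delta}\,ar^n\tau^2 .$$
Choosing $\delta$ small in terms of $d$ proves the lemma. ∎

If the two configurations coincide, then (5.1) and Lemma 6 give $\lambda'-\lambda\ge-\frac12|\lambda'-\lambda|$. So $\lambda'\ge\lambda$, and equality holds by symmetry. This completes the proof of Proposition 1(1).

**Lemma 7.** *Suppose $\lambda'\le\lambda$. If no hole is relocated, then*
$$(1-\beta)\mathcal E+\sum_jT_j\psi_j^2\le0.\tag{5.3}$$
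*If hole $i$ is relocated to $q$, then*
$$(1-\beta)\mathcal E+\sum_{j\ne i}T_j\psi_j^2+\frac{u(q)^2\psi_q^2}{\Gamma_i-\Gamma(\rho)+C}\le\frac{\bar f_i^{\,2}\psi_i^2}{\Gamma_i-\Gamma(\rho)-C}.\tag{5.4}$$

*Proof.* The cells are disjoint, so (5.3) follows from (5.1) and Lemma 6. For (5.4) we must also estimate the last two terms of (5.1).

On $S_i$, the weight $h_iv$ is constant up to a factor $1+o(1)$. Its integral $m_i$ is given by (4.4), and $m_i\asymp\varepsilon\bar f_i^{\,2}$. With $\kappa=\|\psi-\psi_i\|_{L^2(S_i)}$, Young's inequality gives
$$\int_{S_i}h_iv\psi^2\le m_i\big(\psi_i^2+o(1)\psi_i\kappa+C_d\kappa^2\big)\le(1+o(\varepsilon))\,m_i\psi_i^2+\beta\int_{B_i}v^2|\nabla\psi|^2 .$$

The mean of $v$ on $S_q$ is $(1+O(\varepsilon))u(q)$, by (4.2). So by Lemma 4 the mean of $v'=v\psi$ on $S_q$ is
$$u(q)\Big[(1+O(\varepsilon))\psi_q+O_d(\sqrt\varepsilon)\,\|\psi-\psi_q\|_{L^2(S_q)}\Big].$$
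Apply (4.4) to $\Omega'$ and use Young's inequality again:
$$\int_{S_q}h_i'v'\ge\frac{u(q)^2\psi_q^2}{\Gamma_i-\Gamma(\rho)+C}-\beta\int_{B_q}v^2|\nabla\psi|^2 .$$
Inserting both bounds in (5.1) proves (5.4). ∎

## 6. A maximizer is extremal

Let $\Omega$ maximize $\lambda_1$ among reduced domains. Every admissible change of configuration of the kind allowed in §5 produces a reduced domain $\Omega'$ to which Lemma 7 applies.

### Step 1. An exchange inequality

Let $R(p,q)$ be the best constant such that, for all $\psi\in H^1(M)$, the squared difference of the means of $\psi$ on $\partial B(p,\rho)$ and $\partial B(q,\rho)$ is at most $R(p,q)\int v^2|\nabla\psi|^2$.

Let $q$ be at distance at least $d$ from all centres. Relocate hole $i$ to $q$ and change nothing else, so that all $T_j$ vanish. We have $0<\psi_i\le\psi_q+\sqrt{R(p_i,q)\mathcal E}$. So (5.4) and the Cauchy–Schwarz inequality give
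$$\frac{\Gamma_i-\Gamma(\rho)-C}{\bar f_i^{\,2}}\le\frac{\Gamma_i-\Gamma(\rho)+C}{u(q)^2}+\frac{R(p_i,q)}{1-\beta}.\tag{6.1}$$

A *chain* from $p$ to $q$ is a finite sequence $(x_l)$ from $p$ to $q$, with consecutive distances at most $1$, that splits into at most three $\frac12$-separated families. We claim that for any chain, if $\operatorname{dist}(p,q)\ge\delta$,
$$R(p,q)\le\frac{\Gamma(\rho)+C_\delta}{v(p)^2}+\frac{\Gamma(\rho)+C}{v(q)^2}+C\sum_l\frac1{v(x_l)^2}.\tag{6.2}$$

Let $Y_p=|\Gamma'(|x|)|\,\mathbf 1_{\{\rho<|x|<1\}}$ in normal coordinates at $p$, and define $Y_q$ likewise. Integrate radially from radius $\rho$ to radius $1$ at $p$ and $q$. Then use the $L^1$ trace and Poincaré inequalities along the chain. This bounds the difference of the two means by $\int Y|\nabla\psi|$, where
$$Y=(1+o(1))(Y_p+Y_q)+C\sum_l\mathbf 1_{B(x_l,2)} .$$
Hence $R(p,q)\le\int Y^2/v^2$. The balls $B(x_l,2)$ have bounded overlap, and
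$$\int Y_p^2\le\Gamma(\rho)+C,\qquad \int Y_p\le C,\qquad \int Y_pY_q\le C_\delta .$$
Lemma 4 now gives (6.2).

### Step 2. There is room near an almost-maximum of $u$

Fix $A\ge1$, and suppose that
$$\max_{\bar B(q,1)}u\le(1+A\varepsilon)u(q).\tag{6.3}$$
The ball $B(q,1)$ contains points where $u=v$, so $u(q)=(1+o(1))v(q)$. By (4.2) at $q$, with $t_1=0$ and $t_2=1$,
$$\sum_j\int_{B(q,1)}\big(\Gamma(\operatorname{dist}(q,\cdot))-\Gamma(1)\big)\,d\mu_j\le CA\varepsilon\,u(q).$$
If $\operatorname{dist}(q,p_j)\le\frac12$, then $|\mu_j|\ge c\varepsilon u(q)$, so $\Gamma(\operatorname{dist}(q,p_j)+2r)\le CA$. Thus $q$ is at distance at least $c_A>0$ from all centres, and $c_A$ does not depend on $d$.

We will choose $A$ depending only on $n$, and we require $d<c_A$.

### Step 3. An upper bound for $u$

We claim that, for every $i$,
$$u\le\bar f_i\Big(1+\frac{\Gamma(\rho)+C}{\Gamma_i}\Big)\quad\text{on }\bar B(p_i,1),\tag{6.4}$$
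$$u\le(1+o(1))\bar f_i\quad\text{on }B(p_i,L\varepsilon^{-1/2}),\ \text{ for each fixed }L.\tag{6.5}$$

Take $y_0$ in the relevant ball with $u(y_0)>0$. As long as $y_l$ fails (6.3), let $y_{l+1}$ maximize $u$ on $\bar B(y_l,1)$. Since $u$ is bounded, this process stops at a point $q=y_m$ that satisfies (6.3).

By construction, $\operatorname{dist}(y_l,y_{l'})>1$ whenever $l'\ge l+2$. Let $x_1=p_i,x_2,\dots$ be points at unit spacing on a minimizing geodesic from $p_i$ to $y_0$. These points, followed by $y_0,\dots,y_m$, form a chain.

By the choice of $\beta$, we have $\Gamma(\rho)/(1-\beta)\le\Gamma(\rho)+1$ and $1/(1-\beta)\le2$. So (6.1), (6.2) and Step 2 give
$$\frac{\Gamma_i-2\Gamma(\rho)-C_A}{\bar f_i^{\,2}}\le\frac{\Gamma_i+C}{u(q)^2}+C_1\sum_{l<m}\frac1{u(y_l)^2}+C_1\sum_l\frac1{v(x_l)^2}.$$
Here we used $u\le v$. The constant $C_1$ depends only on $n$.

For $l<m$ we have $u(y_{l+1})>(1+A\varepsilon)u(y_l)$, and hence
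$$u(y_l)^{-2}-u(y_{l+1})^{-2}\ge A\varepsilon\,u(y_l)^{-2}.$$
Fix a dimensional constant $A$ with $A\varepsilon\Gamma_i\ge C_1$ for all $i$. The first sum is then absorbed by telescoping:
$$\frac{\Gamma_i-2\Gamma(\rho)-C}{\bar f_i^{\,2}}\le\frac{\Gamma_i+C}{u(y_0)^2}+C_1\sum_l\frac1{v(x_l)^2}.$$
By Lemma 4, the last sum is at most $C\bar f_i^{-2}$ in the situation of (6.4), and at most $C_{d,L}\,\varepsilon^{-1/2}\bar f_i^{-2}$ in that of (6.5). Since $\Gamma_i\asymp1/\varepsilon$, both claims follow.

### Step 4. The holes stay apart

Suppose $\delta=\operatorname{dist}(p_i,p_j)\le\frac12$ with $i\ne j$. Apply (4.2) to $u$ at $p_i$, with $t_1=\rho$ and $t_2=1$. Keep only the contributions of $\mu_i$ and $\mu_j$, and use (4.4):
$$\bar u(1)\ge\bar f_i\Big(1+\frac{\Gamma(\rho)+c\,\Gamma(\delta+2r)-C}{\Gamma_i}\Big).$$
Compare this with (6.4). The terms $\Gamma(\rho)$ cancel, leaving $\Gamma(\delta+2r)\le C$. So all centres are at distance at least $c_2>0$ from one another, and $c_2$ does not depend on $d$.

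**We now fix a small $d<\min(c_A,c_2/3)$.** The centres of the maximizer are then more than $3d$ apart.

### Step 5. First-order conditions

Move one centre $p_j$ by taking $z_j=\eta b_j$, with $\eta>0$ small. This is admissible by Step 4. By (3.4) and the centring condition for $K_j'$,
$$\int_{K_j'}x\,dV=r|K_j|\,\big(z_j+o(1)|z_j|\big).$$
Thus $T_j\ge a_jr^n|b_j|^2(c\eta-C_d\eta^2)$, and all other $T_l$ vanish. By (5.3),
$$b_j=0\quad\text{for all }j.\tag{6.6}$$

Next suppose $s_j<1+\sigma$ and $s_l>1-\sigma$, with $j\neq l$. Transfer a small volume $\eta$ from hole $l$ to hole $j$. Then (5.3) gives
$$\frac{(\psi_j-\psi_l)^2}{2R(p_j,p_l)}+\eta a_j(1-C'\eta)\psi_j^2-\eta a_l(1+C'\eta)\psi_l^2\le0,$$
where $C'$ and $R(p_j,p_l)$ do not depend on $\eta$. If $a_j>a_l$, this quadratic form is positive definite for small $\eta$, which is impossible. So $a_j\le a_l$.

Put $\Lambda=\max\{a_j:s_j<1+\sigma\}$. We have shown that
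$$a_j\le\Lambda\ \text{ if }s_j<1+\sigma,\qquad a_j\ge\Lambda\ \text{ if }s_j>1-\sigma.\tag{6.7}$$
Normalize $u$ so that $n\omega r^{n-1}\Gamma(r)\sqrt\Lambda=1$. Let $\Pi$ be the nearest-point projection of $\mathbb R$ onto $[1-\sigma,1+\sigma]$. By (4.5) and (6.7),
$$s_j=\Pi(\bar f_j)+o(1).\tag{6.8}$$
It remains to show that $\max_j|s_j-1|\to0$.

### Step 6. The sizes in case (I)

Choose $i$ minimizing $\bar f_i$. The function $v$ is superharmonic outside the cells, so Lemma 4 gives $v\ge(1-o(1))\bar f_i$ on $M$.

Let $q$ be a maximum point of $u$. By Step 2, we may use $q$ in (6.1). The lower bound for $v$ and the trace inequality give
$$R(p_i,q)\le C_d(1+\mathcal R)\bar f_i^{-2}=o(1)\,\Gamma_i\bar f_i^{-2}.$$
Hence $\max u\le(1+o(1))\bar f_i$. By (6.8), all sizes agree up to $o(1)$. Since $\sum s_j^n=N$, they all tend to $1$.

Moreover, $\lambda\int u=\sum|\mu_j|\ge c\varepsilon N\bar f_i$. This gives $\lambda\ge c\varepsilon N/|M|$.

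### Step 7. The sizes in case (II)

Now $n=2$ and $|M|=N$. The quantity $R(p,q)$ may be too large for the argument of Step 6. We compensate for the relocation by changing the sizes of many nearby holes.

*The eigenvalue satisfies $\lambda\ge c\varepsilon$.* For a large dimensional constant $C_0$, a maximal $C_0$-separated set has at most $N$ points. Extend it to an admissible configuration with all sizes equal to $1$. If $F$ vanishes on $B(p,r/2)$, radial integration gives
$$\int_{B(p,C_0)}F^2\le C\varepsilon^{-1}\int_{B(p,C_0)}|\nabla F|^2 .$$
Summing over the $C_0$-separated set shows that this configuration has eigenvalue at least $c\varepsilon$. The same bound holds for the maximizer.

*There are many holes everywhere.* Suppose $B(x,L\varepsilon^{-1/2})$ contains $m$ centres. Use as a test function the product of $\min_j\varphi_j$ from §2 and a standard cutoff supported in the ball of half this radius. We get
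$$\lambda\,(cL^2/\varepsilon-Cm)\le C+Cm\varepsilon .$$
So there is a constant $L_0$ such that, for each fixed $L\ge L_0$,
$$m\ge cL^2/\varepsilon.\tag{6.9}$$

*The sizes vary slowly.* By (6.5) and (6.8), for each fixed $L$,
$$\bar f_j/\bar f_i\to1\quad\text{and}\quad s_j-s_i\to0\qquad\text{if }\operatorname{dist}(p_i,p_j)\le L\varepsilon^{-1/2}.\tag{6.10}$$
By (6.9) and the connectedness of $M$, any two centres are joined by a sequence of centres with steps at most $3L_0\varepsilon^{-1/2}$. So the sizes are $o(1)$-dense in the interval $[\min s_j,\max s_j]$, which contains $1$.

*A competitor.* Suppose $\max|s_j-1|\not\to0$. Along a subsequence there are holes $i,l$ and numbers $1-\sigma<t<t'<1+\sigma$ with $s_i\to t$ and $s_l\to t'$. By (6.8), $\bar f_i\to t$ and $\bar f_l\to t'$.

Fix $\zeta\in(t^2,t'^2)$ and a large $L$. By (6.9), choose sets of indices $J$ and $J'$, not containing $i$, with the same cardinality $m\ge cL^2/\varepsilon$, whose centres lie within $L\varepsilon^{-1/2}$ of $p_i$ and $p_l$ respectively. By (6.10), the corresponding sizes tend to $t$ and $t'$. So $J$ and $J'$ are disjoint, and $a_j=\Lambda$ on both by (6.7).

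Choose $q$ at distance $3d/2$ from $p_l$. By Step 4 it is at distance at least $d$ from all centres, and $u(q)\to t'$. Put
$$\eta=\frac{4\pi\zeta}{m\varepsilon}\le\frac C{L^2}.$$
Relocate hole $i$ to $q$. Increase the area of each hole in $J$ by $\eta\pi r^2$, and decrease the area of each hole in $J'$ by the same amount. For large $L$ the new configuration is admissible.

Our normalization reads $\Lambda\pi r^2=\varepsilon^2/4\pi$. So (5.4), divided by $\varepsilon$, gives
$$\frac{\mathcal E}{2\varepsilon}+\Big[\frac{\zeta(1-C_d\eta)}m\sum_{j\in J}\psi_j^2-(t^2+o(1))\psi_i^2\Big]+\Big[(t'^2-o(1))\psi_q^2-\frac{\zeta(1+C_d\eta)}m\sum_{j\in J'}\psi_j^2\Big]\le0.\tag{6.11}$$
Fix $L$ so large that $\zeta(1-C_d\eta)-t^2$ and $t'^2-\zeta(1+C_d\eta)$ are bounded below by a positive constant.

Apply (6.2) along geodesics, and use Lemma 4. For $j\in J$ and $j'\in J'$ this gives
$$(\psi_j-\psi_i)^2+(\psi_{j'}-\psi_q)^2\le C_{d,L}\,\varepsilon^{-1/2}\mathcal E=o(1)\,\mathcal E/\varepsilon .$$
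By Young's inequality, the left side of (6.11) is therefore at least $c'(\psi_i^2+\psi_q^2)$ for some $c'>0$. This is a contradiction. Hence $\max|s_j-1|\to0$.

### Step 8. Conclusion

In both cases the size constraints $|s_j-1|\le\sigma$ are inactive. By (6.6) and (6.7), $|\nabla u|^2=\Lambda$ on all of $\partial\Omega$.

We use the regularity theorem of Kinderlehrer and Nirenberg [KN]: if $\partial\Omega$ is $C^1$ and $u\in C^2(\bar\Omega)$ solves an elliptic equation with smooth coefficients, with $u=0$ and $|\nabla u|$ a nonzero constant on $\partial\Omega$, then $\partial\Omega$ is smooth. Our $\partial\Omega$ and $u$ are $C^{2,\alpha}$, so $\Omega$ is a smooth extremal domain. Lemma 3 gives $\|w_j-1\|_{C^{2,\alpha}}=o(1)$. This proves Proposition 1. ∎

## 7. Proofs of Theorems A and B

Let $g_0$ be the given metric on $M$. Choose $\rho_0>0$ such that $\rho_0^{-2}g_0$ satisfies the bounds in (H2). Given $N$ and $\theta$, put
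$$\ell_*=(|M|_{g_0}/N)^{1/n},\qquad r_*=(\theta/\omega)^{1/n},\qquad \varepsilon_*=1/\Gamma(r_*),$$
$$\ell=\begin{cases}\ell_*\,r_*^{1-1/n},&n\ge3,\\ \min(\ell_*,\rho_0\varepsilon_*),&n=2,\end{cases}\qquad g=\ell^{-2}g_0,\qquad r=\frac{r_*\ell_*}{\ell}.$$
Reduced domains then have $g_0$-volume $(1-\theta)|M|_{g_0}$. Hypothesis (H1) holds because $\ell\le\ell_*$. Hypothesis (H2) holds if $\ell/\varepsilon\le\rho_0$.

When $\ell/\varepsilon\le\rho_0$, apply the Poincaré inequality on dyadic balls with $g_0$-radii between $\ell$ and $c\rho_0$, and then on $M$. This gives
$$\mathcal R\le C+C_M\ell^{n-2}\quad(n\ge3),\qquad \mathcal R\le C\log^2(\rho_0/\ell)+C_M\quad(n=2).\tag{7.1}$$

**Proof of Theorem A(b).** Fix $M$, and take any sequence with $\theta_k\to0$ and $N_k\ge1$.

If $n\ge3$, then $r=r_*^{1/n}\to0$ and $\ell/\varepsilon=C\ell_*r\to0$. So (H2) holds, and (I) follows from (7.1).

If $n=2$, then $r_*\le r\le C_Mr_*/\varepsilon_*$. So $r\to0$, $\varepsilon\ge\varepsilon_*$ and $\varepsilon/\varepsilon_*\to1$. In particular (H2) holds. When $\ell=\ell_*$, we are in case (II). When $\ell=\rho_0\varepsilon_*$, (7.1) gives (I).

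Thus Proposition 1 applies along a subsequence of every such sequence. Arguing by contradiction, there is $\theta_0(M)>0$ such that its existence, uniqueness, separation and eigenvalue statements hold for all $\theta\le\theta_0(M)$ and all $N\ge1$. ∎

**Proof of Theorem A(a).** Call $(M,N,\theta)$ *fine* if

* $\ell_*\le\rho_0$ and $C_M\ell_*^{n-2}\le1$, when $n\ge3$;
* $\ell_*\le\rho_0\varepsilon_*$, when $n=2$.

Every sequence of fine triples with $\theta_k\to0$ satisfies (H1)–(H3) for large $k$, even if the manifolds vary. So there is $\theta_n>0$, depending only on $n$, such that the required domain exists for every fine triple with $\theta\le\theta_n$.

For fixed $M$, all triples with $\theta_0(M)\le\theta\le\theta_n$ are fine once $N$ exceeds some $N_0(M)$. Smaller values of $\theta$ are covered by (b). ∎

**Proof of Theorem B.** Fix $M$ and $N$. For $0<\theta\le\theta_0(M)$, let $\lambda^*(\theta)$ be the largest first eigenvalue of a reduced domain, measured in $g_0$. It is attained by an extremal domain with $N$ holes.

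We check that $\lambda^*$ is continuous. The hole radius $r_*\ell_*$ and the required separation $d\ell$ are continuous in $\theta$. As in §3, if $\theta_m\to\theta>0$, reduced domains for $\theta_m$ subconverge to a reduced domain for $\theta$, and the eigenvalues converge. This gives upper semicontinuity.

A maximizing configuration for $\theta$ satisfies the separation constraint strictly, so it is admissible for $\theta_m$ when $m$ is large. The corresponding reduced domains subconverge to a reduced domain for $\theta$ with the same configuration. Its eigenvalue is $\lambda^*(\theta)$, by Proposition 1(1). This gives lower semicontinuity.

By (2.2) and Proposition 1(2), the eigenvalue in the metric $g$ is comparable to $\varepsilon N/|M|_g$. Rescaling, and decreasing $\theta_0(M)$ if necessary, we get
$$c\,\varepsilon_*\ell_*^{-2}\le\lambda^*(\theta)\le C\,\varepsilon_*\ell_*^{-2}.$$
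Hence $\lambda^*(\theta)\to0$ as $\theta\to0$, while $\lambda^*(\theta_0(M))\ge c(M)N^{2/n}$. The intermediate value theorem completes the proof. ∎
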